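\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cH}{{\cal H}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cS}{{\cal S}}
\newcommand{\ep}{\epsilon}
\newcommand{\ze}{\zeta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}

\begin{document}

\title{Passive Scalar: Analytic Scaling Exponents\\ and the Inertial-Range Distribution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Inertial-range statistics are derived, without closure or small parameter, for a passive scalar carried by a white-in-time, scale-invariant Gaussian velocity field. Every dimension $d\ge2$ and every diffusivity exponent $0<\xi<2$ is covered. Absolute moments of real order $q$ of the scalar difference $\theta$ across a distance $r$ are asymptotically pure powers $r^{\ze_q}$. The universal exponent $\ze_q$ is real-analytic, with $\ze_q'>0$ and $\ze_q''<0$. Scaling is therefore anomalous, and it does not saturate at any finite order. The multifractal form of the probability distribution of $\theta$ is obtained together with its prefactor. The conditional mean of the diffusion term is locally linear in $\theta$, with a slope fixed by $\ln|\theta|/\ln r$.
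\end{abstract}

A scalar advected by a white velocity field \cite{K68} has served for three decades as the standard model of turbulent intermittency. Its anomalous exponents have been traced to zero modes of the moment equations and calculated by formal expansions at small $\xi$ and at large $d$ \cite{ZM,FGV}. The moment equations reach only integer orders. They do not directly give the probability distribution function (pdf) of the scalar difference.

Much less has been proved. The model is well defined at zero diffusivity \cite{LR,Hak}, and its second-order theory is sharp \cite{DGP}. Bagnara and Pappalettera \cite{BP} found the regularity threshold at higher orders for rough initial data, a result that concerns the initial instant and not the steady state. For a different model, with frozen velocity, Armstrong and Zahedi \cite{AZ} have proved anomalous scaling and found the exponents to leading order in a small Hurst exponent. I know of no previous proof, for the white model, that the higher structure functions are power laws.

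Kraichnan \cite{K97} assumed power laws and related the exponents to the pdf and to conditional means of the dissipation. He argued that $\ze_q$ grows at least as $\sqrt q$ if the conditional dissipation is monotonic in $|\theta|$, and he computed the pdf implied by his linear ansatz. Others have predicted that $\ze_q$ tends to a constant \cite{Sat}. The large-$d$ instanton calculation makes $\ze_q$ exactly constant above a critical order \cite{BL}, and simulations have been read as showing saturation at low order \cite{Cel}.

Here the power laws are proved at real orders, and the exponents are shown to be analytic, strictly increasing, and strictly concave. No hypothesis is made about the dissipation. Sharp asymptotic forms follow for the pdf and for the two conditional means of Ref.~\cite{K97}. The method is to write the dynamics exactly as a product of independent random compact operators, one for each step in scale, and to prove a spectral gap for the associated transfer operator. That anomalous exponents should be Perron--Frobenius eigenvalues was proposed by Mailybaev and Thalabard, from a hypothesis of hidden symmetry \cite{MT}. An approximate product of random matrices underlies Ref.~\cite{AZ}. The spectral argument follows the plan of Guivarc'h and Le Page for finite invertible matrices \cite{GL}; the infinite-dimensional version needed here is proved below.

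The scalar $T$ satisfies
\begin{equation}
\partial_tT+{\bf u}\cdot\nabla T=\kappa\nabla^2T+{\cal F}
\label{eq}
\end{equation}
in ${\mathbb R}^d$, $d\ge2$. The velocity is Gaussian and white in time. Its spectral tensor is proportional to $k^{-d-\xi}(I-\hat k\hat k)$ at all wavenumbers, with $0<\xi<2$. Units are chosen so that the distance between two particles diffuses under
\begin{equation}
\cM=r^{1-d}\,\partial_r\,r^{d-1+\xi}\,\partial_r .
\label{M}
\end{equation}
Put $\ga=2-\xi$, the known second-order exponent. The limit $\kappa\to0$ is taken first, so that the inertial range is $r\to0$.

Let $\chi$ be a nonzero, radial, positive-definite Schwartz function. Two problems are treated. In the {\it steady state}, ${\cal F}$ is Gaussian with covariance $\chi(x-x')\delta(t-t')$. In {\it free decay}, ${\cal F}=0$, and $T$ starts as a Gaussian field with covariance $\chi$ and is observed after unit time. Source and initial field have zero mean and are independent of ${\bf u}$. Let $\theta$ be the difference of $T$ across distance $r$, let $P(\theta,r)$ be its pdf, and let $S_q(r)=\av{|\theta|^q}$.

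The main result is the following. {\it There is a real-analytic function $\ze_q$ on $0<q<\infty$, determined by $d$ and $\xi$ alone, with
\begin{equation}
\ze_q>0,\qquad \ze_q'>0,\qquad \ze_q''<0,
\label{shape}
\end{equation}
that governs both problems. Fix $q>0$, with $q\ge1$ in the case of the two-dimensional steady state. Then, as $r\to0$,
\begin{equation}
S_q(r)=a_q\,r^{\ze_q}\,[1+O(r^c)]
\label{power}
\end{equation}
for some $a_q>0$ and $c>0$. Moreover, with $h=\ze_q'$ and $\Sigma^2=|\ze_q''|\ln(1/r)$,
\begin{equation}
\frac{|\theta|^{q+1}P(\theta,r)}{S_q(r)}=\frac1{2\sqrt{2\pi}\,\Sigma}
\left[\exp\left(-\frac{(\ln|\theta|-h\ln r)^2}{2\Sigma^2}\right)+o(1)\right],
\label{pdf}
\end{equation}
uniformly in $\theta\ne0$.}

By (\ref{shape}), $\ze_q/q$ is strictly decreasing and there is no critical order. At $|\theta|=r^h$, Eq.~(\ref{pdf}) gives $|\theta|P\propto r^{\ze_q-qh}/\sqrt{\ln(1/r)}$. This is the Parisi--Frisch formula, with the logarithmic factor known from multiplicative cascade models \cite{PF}. The conditional means are given in (\ref{cond}). In the derivation, $C$, $c>0$, and $\varrho<1$ denote constants that may change from line to line.

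The starting point is the Lagrangian form of (\ref{eq}). Let $W(t,x)$ be the time integral of the velocity that carries particles backward from the instant of observation. Only its spatial differences are finite, so a frame must be chosen. {\it Frame $\ell$} will mean the field
\[
W(t,x)-W_<(t,0)+\ell^{\xi/2}\beta(t),
\]
where $W_<$ contains the modes $k<1/\ell$ and $\beta$ is an independent Brownian motion, counted as part of the flow. A change of frame translates all particles together. Since ${\bf u}$ is homogeneous and white, it does not alter the statistics of relative positions. The scaling $x\to x/\ell$, $t\to t/\ell^\ga$ takes frame $\ell$ into frame 1.

Let $G_t$ propagate particle densities for time $t$ in frame 1. To construct it, retain the modes $k<N$ and replace the others by the molecular diffusivity that has the same effect on a single particle. The resulting propagators form a martingale in $N$, and $G_t$ is the limit. This is the usual zero-diffusivity solution, and three of its standard properties are needed \cite{FGV,LR,Slow}.

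(a) $G_t$ is a random doubly stochastic kernel, and hence a contraction on $L^1$ and $L^2$. Its adjoint has the same law. The propagators for successive time intervals are independent and compose.

(b) The position $Y_t$ of one particle is a continuous martingale, whose quadratic variation grows at a rate at most $C(1+|Y_t|)^\xi$.

(c) The separation of two particles released together has the Richardson density
\begin{equation}
p_t(r)=c\,t^{-d/\ga}\exp(-r^\ga/\ga^2t).
\label{rich}
\end{equation}

Let $\mu_t$ be the difference of the two densities that start from the two observation points. Given the flow, $\theta$ is Gaussian with zero mean and variance
\begin{equation}
V=\int_0^\infty\chi[\mu_t]\,dt\quad\mbox{(steady state)},\qquad V=\chi[\mu_1]\quad\mbox{(decay)},
\label{V}
\end{equation}
where $\chi[\mu]=\iint\chi(x-y)\mu(x)\mu(y)\,dx\,dy$. The law of $V$ does not depend on the frames used.

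Two further facts about the propagator carry the whole argument. Write $|f|_b$ for the $L^2$ norm of $f(x)\exp(b|x|^{\ga/2})$, and $L^2_b$ for the corresponding space. The first fact is compactness.

(I) {\it If $b>b'\ge0$ and $t>0$, then $G_t$ is almost surely compact from $L^2_b$ to $L^2_{b'}$. Every moment of its norm is bounded for bounded $t$. Every moment of $|G_1\delta_x|_b$ is bounded for bounded $x$.}

To prove this, put $g=G_t\delta_x$. By (c), $g$ is square-integrable, $\av{|g|_0^2}=p_t(0)$, and
\[
\av{|g(\cdot+y)-g|_0^2}=2[p_t(0)-p_t(|y|)]\le C\,t^{-d/\ga}\,|y|^\ga/t .
\]
Comparison of $g$ with its average over balls of radius $\ep t^{1/\ga}$ gives
\[
\Big\langle\int_{|y|>R}g^2dy\Big\rangle\le C\,t^{-d/\ga}\big[\ep^\ga+\ep^{-d}\,{\rm Prob}(|Y_t|>R-\ep t^{1/\ga})\big].
\]
Fix $\eta<\eta'<1$, and let $R\ge1$ and $|x|\le\eta R$. By (b) and the exponential martingale inequality,
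\begin{equation}
{\rm Prob}(|Y_t|>\eta'R)\le C\exp(-cR^\ga/t).
\label{tail}
\end{equation}
The choice $\ep=c_1\exp(-c_2R^\ga/t)$, with $c_1$ and $c_2$ small, then yields
\begin{equation}
\Big\langle\int_{|y|>R}g^2dy\Big\rangle\le C\exp(-cR^\ga).
\label{off}
\end{equation}

Let $X_R$ be the $L^2$ operator norm of the part of $G_t$ that leads from $|x|<\eta R$ to $|y|>R$. It is at most 1, and at most the Hilbert--Schmidt norm. By (\ref{off}), each of its moments is $O(e^{-cR^\ga})$. A sum over shells $R\le|y|<R+1$ bounds the norm of $G_t:L^2_b\to L^2_{b'}$ by
\[
e^{b'}+\sum_{R=1}^\infty e^{b'(R+1)^{\ga/2}}\big[X_R+e^{-b(\eta R)^{\ga/2}}\big].
\]
If $b\eta^{\ga/2}>b'$, this series converges and has all moments. The restriction of $G_t$ to functions supported in a ball is Hilbert--Schmidt, so $G_t:L^2_b\to L^2$ is compact. The sum over shells is thus a norm-convergent sum of compact operators.

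Finally, $\av{|G_t\nu|_0^2}\le p_t(0)$ for any probability measure $\nu$, by convexity, and $|G_t\delta_x|_0$ cannot increase with $t$. Division of the unit time interval into $m$ parts therefore gives
\[
{\rm Prob}(|G_1\delta_x|_0^2>y)\le[p_{1/m}(0)/y]^m .
\]
Hence $|G_1\delta_x|_0$ has all moments. The Schwarz inequality then extends (\ref{off}) at $t=1$ to all moments, and a sum over shells completes the proof of (I).

Now fix a scale ratio $\La>1$. Let $\cH$ be the real Hilbert space of functions $v\in L^2_1$ with $\int v=0$, normed by $\|v\|=|v|_1$. Define
\begin{equation}
(Av)(x)=\La^d\,(G_\tau v)(\La x),\qquad \tau=\La^\ga-1 .
\label{A}
\end{equation}
The dilation maps $L^2_{b_0}$ onto $L^2_1$, where $b_0=\La^{-\ga/2}<1$. By (I), $A$ is a compact operator on $\cH$ whose norm has all moments.

Write $r=\rho\La^{-n}$ with $1\le\rho<\La$. Use frame $\La^{-n}$ up to time $\La^{-n\ga}$, and frame $\La^j$ between the times $\La^{j\ga}$ and $\La^{(j+1)\ga}$, $j\ge-n$. Let $v_j(x)=\La^{jd}\mu_t(\La^jx)$ at $t=\La^{j\ga}$. Scale invariance gives the exact recursion
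\begin{equation}
v_{j+1}=A_jv_j ,
\label{rec}
\end{equation}
where the $A_j$ are independent copies of $A$. The starting vector $v_{-n}$ is independent of them and has the law of $u_\rho=G_1(\delta_x-\delta_0)$ with $|x|=\rho$. By (I), the moments of $\|u_\rho\|$ are bounded uniformly in $\rho$.

The second fact is that one step can nearly erase a given vector while it turns another into almost any direction.

(II) {\it Let $u,v\in\cH$ be linearly independent. There is a dense set of $g\in\cH$ such that $(0,\ep g)$ lies in the support of the law of $(Au,Av)$ for all sufficiently small $\ep>0$.}

The proof uses a brief, violent stirring. Let ${\bf w}(t,x)$, $0\le t\le1$, be smooth, solenoidal, and compactly supported, and let $U$ be transport by its time-one map. Add $t_0^{-1}{\bf w}(t/t_0,x)$ to the velocity for $0\le t\le t_0$, and call the new propagator $\tilde G_t$. The added field lies in the Cameron--Martin space; a shift of $\beta$ cancels the shift of $W_<(t,0)$. The law of $\tilde G_t$ is therefore equivalent to that of $G_t$.

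As $t_0\to0$, property (b) and Gronwall's inequality show that $Y_{t_0}$ tends in probability to the image of its starting point under the time-one map. For continuous $f$ of compact support, and then by density for all $f\in L^2$, contractivity gives
\[
\av{|\tilde G_{t_0}f-Uf|_0^2}\le2|f|_0^2-2\av{(\tilde G_{t_0}f,Uf)}\to0 .
\]
The case ${\bf w}=0$ shows that $G_tf\to f$ in mean square as $t\to0$. Hence, for fixed $s$,
\[
|\tilde G_sf-G_sUf|_0\le|\tilde G_{t_0}f-G_{t_0}Uf|_0\to0
\]
in mean square. Choose $b_0<b_2<b_1<1$. Jensen's inequality gives $(\tilde G_sf)^2\le\tilde G_s(f^2)$, and the added displacement is bounded, so that (\ref{tail}) persists for large $R$. It follows that $\av{|\tilde G_sf|_{b_2}^2}\le C|f|_{b_1}^2$, uniformly in $t_0$. By interpolation, both limits $G_tf\to f$ and $\tilde G_sf\to G_sUf$ hold in $L^2_{b_0}$ when $f\in L^2_{b_1}$.

Let $\cS\subset L^2_{b_0}\times L^2_{b_0}$ be the support of $(G_\tau u,G_\tau v)$, and fix $0<s<\tau$. Call a pair $(f_1,f_2)$ {\it allowed} if $(G_sf_1,G_sf_2)\in\cS$ almost surely. By (I), a weak limit in $L^2_{b_2}$ of a sequence of allowed pairs is allowed. By the stirring argument, $U$ maps allowed pairs in $L^2_{b_1}$ to allowed pairs. Now for $d\ge2$, every doubly stochastic operator on a cube is a weak limit of operators $U$ whose fields ${\bf w}$ are supported in the cube \cite{BG}. Thus allowed pairs in $L^2_{b_1}$ remain allowed under every doubly stochastic operator that is the identity outside a bounded set.

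Every pair in the $L^2_{b_1}$ support of $(G_{\tau-s}u,G_{\tau-s}v)$ is allowed, by (a). One such pair $(u',v')$ is linearly independent. Indeed, $\av{G_t\otimes G_t}$ is a strongly continuous semigroup of symmetric operators on $L^2({\mathbb R}^{2d})$. By the spectral theorem it is injective, and so it cannot annihilate $u\wedge v$.

Choose bounded, compactly supported functions $\psi_u,\psi_v$ with zero integrals, biorthogonal to $u',v'$. Let $\varphi$ be any bounded, compactly supported function with zero integral. Take $\pi_1$ to be one half of the indicator of a large ball, corrected by multiples of $\psi_u$ and $\psi_v$ so that $\int\pi_1u'=\int\pi_1v'=0$. The corrections are small, since $\int u'=\int v'=0$. We may thus suppose that $1/4\le\pi_1\le3/4$ on the ball, and that the ball contains the supports of $\varphi$, $\psi_u$, and $\psi_v$. For $R$ still larger, put $\pi_2=1_{|x|<R}-\pi_1$. Let $J$ be the identity outside radius $R$, and let its kernel inside be
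\[
J(y,x)=\sum_{i=1,2}\frac{\pi_i(y)\pi_i(x)}{\int\pi_i}+\ep\,\varphi(y)\psi_v(x).
\]
This is doubly stochastic when $\ep$ is below a bound that does not depend on $R$. The integrals of $u'$ and $v'$ over $|x|<R$ are $O(R^d\exp(-b_1R^{\ga/2}))$. Hence $(Ju',Jv')\to(0,\ep\varphi)$ in $L^2_{b_2}$ as $R\to\infty$, and $(0,\ep\varphi)$ is allowed.

It follows that $(0,\ep g)\in\cS$ for every $g$ in the support of $G_s\varphi$. As $s\to0$, such $g$ come arbitrarily close to $\varphi$. The functions $\varphi$ are dense among functions of zero integral in $L^2_{b_0}$, and so the dilation in (\ref{A}) gives (II).

The next task is to find the growth of the products in (\ref{rec}). Let $B_n$ be a product of $n$ independent copies of $A$. Fix $q>0$ and put $Z_n=\av{\|B_n\|^q}$. This sequence is submultiplicative, so that
\begin{equation}
\la=\la_q=\lim_{n\to\infty}Z_n^{1/n}\equiv\La^{-\ze_q}
\label{lam}
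\end{equation}
exists, and $Z_n\ge\la^n$. Equation (\ref{lam}) defines $\ze_q$; independence of $\La$ is shown later. By (b), the dipole moment ${\bf p}(v)=\int xv\,dx$ satisfies
\begin{equation}
\av{{\bf p}(Av)}={\bf p}(v)/\La .
\label{dip}
\end{equation}
Thus $\la_1\ge1/\La$, and H\"older's inequality makes every $\la_q$ positive.

One device is used repeatedly. The unit ball of $\cH$ is compact and metrizable in the weak topology, and so is the unit ball of operators in the weak operator topology. Let $A,A',A''$ be independent copies. Since they are compact, the maps $v\mapsto Av$ and $B\mapsto A'BA$ turn weak convergence into norm convergence. The averages compared below are therefore weakly continuous, by dominated convergence. If $\Phi,\Psi\ge0$ are weakly continuous, and $\Phi$ vanishes wherever $\Psi$ does, compactness gives, for each $\ep>0$,
\begin{equation}
\Phi\le\ep+C_\ep\Psi\qquad\mbox{on the unit balls.}
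\label{cmp}
\end{equation}

The first application removes any subexponential factor from $Z_n$; compare the quasi-multiplicativity of irreducible matrix products \cite{FK}. Put $\Phi(B)=\av{\|A'BA\|^q}$, and compare $\Phi(B)\Phi(B')$ with $\av{\|A'B'A''BA\|^q}$. If $BA\ne0$ and $A'B'\ne0$, then (II) shows that, with positive probability, $A''$ takes a nonzero vector in the range of $BA$ out of the kernel of $A'B'$. Thus (\ref{cmp}) applies. Use homogeneity, and average over independent products $B_n,B_n'$. With $z_n=Z_n/\la^n$ and $\ep=\la^4/2$, the result is
\[
z_{n+2}^2\le\tfrac12z_n^2+Cz_{2n+3}.
\]
Suppose that $z_n^*=\max_{j\le n}z_j$ were unbounded. Then $z^*_{2n}\ge(z_n^*)^2/2C$ for all large $n$. Iteration would give exponential growth along a subsequence, contrary to (\ref{lam}). Therefore
\begin{equation}
\la^n\le Z_n\le C\la^n .
\label{Zn}
\end{equation}

By (\ref{Zn}), the functions $\la^{-n}\av{\|B_nv\|^q}$ are uniformly H\"older continuous on bounded sets, with exponent $\min(1,q)$. A subsequence of their Ces\`aro means converges pointwise to a function $e$ with the same continuity. It is even, homogeneous of degree $q$, and satisfies
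\begin{equation}
\av{e(Av)}=\la\,e(v).
\label{eig}
\end{equation}
In particular, $e$ is weakly continuous. Let $(f_i)$ be an orthonormal basis of $\cH$. By (II), $\sum_i2^{-i}\av{\|ABf_i\|^q}$ vanishes only at $B=0$, so that (\ref{cmp}) gives
\[
Z_{n+2}\le\ep Z_n+C_\ep\sum_i2^{-i}\av{\|B_{n+1}f_i\|^q}.
\]
With (\ref{Zn}) and small $\ep$, this shows that some $e(f_i)$ is positive. Then (II) and (\ref{eig}) give $e(v)>0$ for all $v\ne0$.

The products that dominate $Z_n$ are nearly of rank one. To see this, consider
\[
\Delta(u,v)=\sqrt{e(u)e(v)}-\la^{-1}\Big\langle\sqrt{e(Au)e(Av)}\Big\rangle .
\]
By (\ref{eig}) and the Schwarz inequality, $\Delta\ge0$. Equality requires $e(Au)e(v)=e(Av)e(u)$ almost surely, which (II) forbids if $u$ and $v$ are independent. The numbers $\la^{-n}\av{\Delta(B_nu,B_nv)}$ form a telescoping series with sum at most $\sqrt{e(u)e(v)}$, and so they tend to zero. The function $\sum_{i,j}2^{-i-j}\Delta(Bf_i,Bf_j)$ vanishes only if the exterior square $\wedge^2B$ does. Hence (\ref{cmp}) gives
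\[
\av{\|{\wedge^2}B_{n+2}\|^{q/2}}\le\ep Z_n+C_\ep\sum_{i,j}2^{-i-j}\av{\Delta(B_nf_i,B_nf_j)} .
\]
By (\ref{Zn}), the left side is $o(\la^n)$. It is also submultiplicative, whence
\begin{equation}
\av{\|{\wedge^2}B_n\|^{q/2}}\le C\la^n\varrho^n .
\label{wedge}
\end{equation}

The transfer operator can now be introduced. Fix $0<\alpha<\min(1,q/2)$. Let $\cB$ be the space of even, complex, $\alpha$-H\"older functions on the unit sphere of $\cH$, with seminorm $[f]$ and norm $\|f\|_\cB=\sup|f|+[f]$. For ${\rm Re}\,z>\alpha$, extend $f$ to $\cH$ by $f(v)=\|v\|^zf(v/\|v\|)$ and $f(0)=0$, and define
\[
\cL_zf(v)=\av{f(Av)} .
\]
For numbers $y\ge y'\ge0$ and bounded $z$,
\begin{equation}
|y^z-y'^z|\le C\,y^{{\rm Re}\,z-\alpha}(y-y')^\alpha .
\label{elem}
\end{equation}
Consequently, for $u$ and $v$ in the unit ball,
\begin{equation}
|\cL_zf(u)-\cL_zf(v)|\le C\|f\|_\cB\,\av{\|A\|^{{\rm Re}\,z-\alpha}\|A(u-v)\|^\alpha}.
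\label{equi}
\end{equation}
Thus $\cL_z$ is bounded on $\cB$, locally uniformly in $z$. Each $\cL_zf(v)$ is analytic in $z$, and so Cauchy's formula makes $\cL_z$ analytic in operator norm. By (\ref{equi}), the image of the unit ball of $\cB$ is weakly equicontinuous. It is therefore totally bounded in the supremum norm.

Let $z=q+is$. For unit vectors $u,v$ with $\|Bu\|\ge\|Bv\|>0$, the directions of $Bu$ and $\pm Bv$ differ by at most $\sqrt2\,\|{\wedge^2}B\|\,\|u-v\|/\|Bv\|^2$. Hence
\[
|f(Bu)-f(Bv)|\le C\big(\|B\|^q\sup|f|+\|B\|^{q-2\alpha}\|{\wedge^2}B\|^\alpha[f]\big)\|u-v\|^\alpha ,
\]
and this holds also when $Bv=0$. Put $B=B_n$, and use (\ref{Zn}), (\ref{wedge}), and H\"older's inequality to get
\begin{equation}
\|\cL_z^nf\|_\cB\le C\la^n\big(\sup|f|+\varrho^n\|f\|_\cB\big).
\label{LY}
\end{equation}
By Hennion's theorem \cite{Hen}, the essential spectral radius of $\cL_z$ is at most $\la\varrho$. The powers of $\cL_z/\la$ are bounded. In particular, the Ces\`aro means of $\la^{-n}\cL_q^n$ converge to a positive projection $\Pi$, with $\Pi\cL_q=\la\Pi$ and $\Pi e=e$.

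This projection is strictly positive:
\begin{equation}
f\in\cB,\ \ f\ge0,\ \ f\not\equiv0\qquad\Longrightarrow\qquad\Pi f>0\ \mbox{everywhere on the sphere.}
\label{pos}
\end{equation}
For (II) gives $\cL_qf(v)>0$ at every $v\ne0$, so that $e\le\ep+C_\ep\cL_qf$ by (\ref{cmp}). Application of $\Pi$ yields $e\le C\ep+C_\ep\la\Pi f$. At a given $v$, take $C\ep<e(v)$.

Suppose now that $\cL_{q+is}f=\omega\la f$, with $|\omega|=1$ and $f\not\equiv0$. Then $\cL_q|f|-\la|f|$ is nonnegative and is annihilated by $\Pi$, so it is zero. It follows that $f$ vanishes nowhere on the sphere, and that $|\av{f(Av)}|=\av{|f(Av)|}$. Thus, for fixed $v$, $f$ has constant phase on the nonzero part of the support of $Av$. By (II), $\ep^{is}f(g)$ has one and the same phase for a dense set of $g$ and all small $\ep$. This forces $s=0$, makes the phase of $f$ constant, and gives $\omega=1$. The eigenspace is one-dimensional, because none of its nonzero members has a zero.

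Hence $\la$ is a simple eigenvalue of $\cL_q$, and the rest of the spectrum lies in a smaller disk. Also, $\cL_{q+is}$ has spectral radius less than $\la$ when $s\ne0$. Analytic perturbation theory \cite{Kato} gives an analytic eigenvalue $\la(z)$ and projection $\Pi_z$, and uniform bounds in operator norm,
\begin{align}
\cL_z^n&=\la(z)^n\Pi_z+O(\la^n\varrho^n)&&\mbox{for $z$ near $q$},\label{gap}\\
\cL_{q+is}^n&=O(\la^n\varrho^n)&&\mbox{for $s$ in a compact set that omits 0}.\label{aper}
\end{align}
The same space $\cB$ serves for all real $z$ near $q$, so $\la(z)=\la_z$ there. This proves that $\ze_q$ is analytic.

Strict concavity comes from a quantitative form of the phase argument. Let $f_s=\Pi_{q+is}e$, extended with degree $q+is$. Fix a unit vector $v_*$ and, by (II), a vector $g\ne0$ such that $g$ and $g/2$ both lie in the support of $Av_*$. Near these two points, $|f_s|\ge c$ and $\arg f_s=s\psi+O(s^2)$ for small $s$. Here $\psi$ is continuous, and $\psi(g)-\psi(g/2)=\ln2$ by homogeneity. For all $v$ near $v_*$, the vector $Av$ falls into each of two small balls about these points with probability at least $c$. The phases of $f_s$ in the two balls differ by at least $c|s|$.

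For any complex random variable $X$, one has $\av{|X|}-|\av X|=\av{|X|[1-\cos(\arg X-\arg\av X)]}$. Therefore
\[
\cL_q|f_s|-|\la(q+is)|\,|f_s|\ge c\,s^2f_* ,
\]
where $f_*\in\cB$ is a fixed nonnegative bump about $\pm v_*$. Apply $\Pi$ and use (\ref{pos}). The result is $\la-|\la(q+is)|\ge cs^2$, which is the statement $\ze_q''<0$.

Next take $f(v)=(\int|v|)^q$. By (a), $\cL_qf\le f$, so that (\ref{pos}) and (\ref{gap}) give $\la_q\le1$. A concave function that is nonnegative on $(0,\infty)$ cannot decrease. Since $\ze_q'$ is nonnegative and strictly decreasing, it is positive. This completes the proof of (\ref{shape}).

An upper bound is also needed:
\begin{equation}
\ze_q\le q\qquad\mbox{if $q\ge1$ or $d\ge3$}.
\label{up}
\end{equation}
It follows from $\av{|{\bf p}(Av)|^q}\ge\La^{-q}|{\bf p}(v)|^q$. For $q\ge1$, this inequality is (\ref{dip}) and Jensen's inequality. For $q<1$, consider the approximate propagators with cutoff $N$. The dipole moment of an evolving density $\mu$ of zero mass is a continuous martingale, with covariance rate proportional to $\int_{k<N}|\hat\mu|^2k^{-d-\xi}(I-\hat k\hat k)\,d^dk$. No eigenvalue of this matrix exceeds $1/(d-1)$ times its trace. If $d\ge3$, It\^o's formula then makes $(|{\bf p}|^2+\ep)^{q/2}$ a submartingale for every $q>0$. Let $\ep\to0$ and $N\to\infty$.

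It remains to pass from the operator products to the variance (\ref{V}). In the steady state write $V=V_*+\sum_{j\ge-n}V_j$, where $V_j$ comes from the times between $\La^{j\ga}$ and $\La^{(j+1)\ga}$, and $V_*$ from the initial interval. When $\int\mu=0$,
\[
\chi[\mu]\le C\Big(\int|x|\,|\mu|\,dx\Big)^2\qquad\mbox{and}\qquad\chi[\mu]\le C|\mu|_0^2 .
\]
Use the first bound for $j<0$ and the second for $j\ge0$. Rescaling and (I) give
\[
\av{V_j^{q/2}}\le Cw_j^q\av{\|v_j\|^q},\qquad
w_j=\begin{cases}\La^{j(1+\ga/2)},&j<0,\\ \La^{-j(d-\ga)/2},&j\ge0.\end{cases}
\]
Likewise, (\ref{tail}) gives $\av{V_*^{q/2}}\le Cw_{-n}^q$. Since $0\le\ze_q\le q$ and $d>\ga$, we have $\la^jw_j^q\le\varrho^{|j|}$. This use of (\ref{up}) is the reason for the restriction $q\ge1$ when $d=2$.

For $m\ge0$, let $\sigma_m(v)^2$ be the sum $\sum_{j\ge-m}V_j$ computed from $v_{-m}=v$. Then $\sigma_m$ is a random seminorm on $\cH$, independent of the earlier steps. Sum the bounds just found, using (\ref{Zn}) and Minkowski's inequality (subadditivity when $q<2$). For $m\le n$, the result is
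\begin{equation}
\av{\sigma_m(v)^q}\le C\la^m\|v\|^q,\qquad \av{V^{q/2}}\le C\la^n,\qquad
\av{[V-\sigma_m(v_{-m})^2]^{q/2}}\le C\la^n\varrho^m .
\label{sig}
\end{equation}
In free decay take $\sigma_m(v)^2=\chi[A_{-1}\cdots A_{-m}v]$. The last difference is then zero, and (\ref{sig}) holds for all $q>0$.

Put $F_m(v)=\av{\sigma_m(v)^z}$ and $M(z,r)=\av{V^{z/2}}$, with $z=q+is$ and $s$ bounded. By (\ref{elem}), (\ref{sig}), and H\"older's inequality, $\|F_m\|_\cB\le C\la^m$ and
\begin{equation}
M(z,r)=\av{(\cL_z^{n-m}F_m)(u_\rho)}+O(\la^n\varrho^m).
\label{match}
\end{equation}
If $s$ stays away from zero, the choice $m=\lfloor n/2\rfloor$ and (\ref{aper}) give
\begin{equation}
M(q+is,r)=O(\la^n\varrho^n).
\label{far}
\end{equation}
If $s$ is small, (\ref{gap}) turns (\ref{match}) into
\[
M(z,r)=\la(z)^nD_m+O\big(\la^n(\varrho^m+\varrho^{n-m})\big),\qquad
D_m(z,\rho)=\la(z)^{-m}\av{(\Pi_zF_m)(u_\rho)} .
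\]
Comparison of $m$ with $m+1$ at $n=2m$ shows that $|D_{m+1}-D_m|\le C|\la/\la(z)|^{2m}\varrho^m$. For small enough $s$, then, $D_m$ converges geometrically to a limit $D$, and
\begin{equation}
M(z,r)=\la(z)^n\,[D(z,\rho)+O(\varrho^n)],
\label{near}
\end{equation}
uniformly in $s$ and $\rho$. For fixed $m$, the moments of $\sigma_m(v)$ of every order are bounded on the sphere. Hence $D_m$ is analytic near $z=q$, with bounds uniform in $\rho$. It follows that $D(q+is,\rho)$ is bounded and is continuous at $s=0$, uniformly in $\rho$.

The amplitude is positive. Since $V\ge\sigma_0(v_0)^2$, we have $D(q,\rho)\ge D_0(q,\rho)$. The function $F_0$ is positive at any $v$ with $\chi[v]>0$, because $G_tv\to v$ as $t\to0$. Such $v$ exist, since $\cH$ is dense in $L^2$. Also, $u_\rho\ne0$ with positive probability, because its mean dipole moment is not zero. Thus $D_0>0$ by (\ref{pos}).

We have now shown that $M(q,r)=r^{\ze_q}[E(r)+O(r^c)]$, where $E$ is bounded and positive and $E(\La r)=E(r)$. This holds for every $\La>1$. The upper bound for one ratio, compared with the values at $r=\La^{-n}$ for another, shows that $\ze_q$ does not depend on $\La$. Let $E$ belong to the ratio 2. For any $\La$, the difference $E(\La r)-E(r)$ tends to zero with $r$. It is invariant under $r\to2r$, and so it is zero. Hence $E$ is constant. Finally $S_q(r)=m_qM(q,r)$, where $m_q$ is the $q$th absolute moment of a unit Gaussian. This proves (\ref{power}).

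The pdf follows from a local limit theorem, by the standard Fourier method \cite{LLT}. Put $X=\frac12\ln V$, and weight the ensemble by $V^{q/2}/M(q,r)$. The characteristic function of $X$ is then $M(q+is,r)/M(q,r)$. By (\ref{near}) and $\ze_q''<0$, it is bounded by $C\exp(-cns^2)$ for small $s$, and $(X-h\ln r)/\Sigma$ tends in law to a unit Gaussian. On the rest of any bounded range of $s$ it is exponentially small, by (\ref{far}). Fourier inversion therefore gives, for the unweighted average,
\begin{equation}
\av{e^{qX}\phi(x-X)}=\frac{M(q,r)}{\sqrt{2\pi}\,\Sigma}\Big[e^{-(x-h\ln r)^2/2\Sigma^2}\int\phi\,dy+o(1)\Big],
\label{llt}
\end{equation}
uniformly in $x$, for every integrable $\phi$ with compactly supported transform. Any Schwartz function differs from such a $\phi$ by at most $\ep/(1+y^2)$. This error is bounded by $C\ep[y^{-2}\sin^2y+(y+\pi/2)^{-2}\cos^2y]$, to which (\ref{llt}) applies. Thus (\ref{llt}) holds for all Schwartz functions.

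With $x=\ln|\theta|$ and $\phi(y)=(2\pi)^{-1/2}\exp[(q+1)y-e^{2y}/2]$, the left side of (\ref{llt}) is exactly $|\theta|^{q+1}P(\theta,r)$. Since $\int\phi\,dy=m_q/2$, Eq.~(\ref{pdf}) follows. The main result is now proved.

The conditional means of Ref.~\cite{K97} can be evaluated from (\ref{llt}). With $x$ and $x'$ the observation points, they are
\[
H=\av{(\nabla_x^2+\nabla_{x'}^2)\theta\mid\theta},\qquad K=\av{|\nabla_x\theta+\nabla_{x'}\theta|^2\mid\theta}.
\]
The steady balance is $\cM P-\partial_\theta(\kappa HP)+[\chi(0)-\chi(r)]\partial_\theta^2P=0$, and homogeneity gives $HP=\partial_\theta(KP)$ \cite{K97,PC}. By symmetry it is enough to take $\theta>0$. Put $Q_1=\int_\theta^\infty P\,d\theta'$ and $Q_2=\int_\theta^\infty Q_1\,d\theta'$. Then
\begin{equation}
\kappa HP=-\cM Q_1+[\chi(0)-\chi(r)]\,\partial_\theta P,\qquad
\kappa KP=\cM Q_2+[\chi(0)-\chi(r)]\,P .
\label{bal}
\end{equation}
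At zero diffusivity, the right sides define the left sides as distributions in $r$. Let an overbar denote an average over the separations $re^y$, at fixed $\theta$, with any fixed, smooth, nonnegative weight of compact support in $y$. {\it Then, for $q$ as in the main result, $r\to0$, and $\ln|\theta|=\ze_q'\ln r+O(\Sigma)$,
\begin{equation}
\frac{\overline{r^\ga\kappa HP}}{\overline P}\sim-\frac{\ze_q(\ze_q+d-\ga)}{q}\,\theta,\qquad
\frac{\overline{r^\ga\kappa KP}}{\overline P}\sim\frac{\ze_q(\ze_q+d-\ga)}{q(q-1)}\,\theta^2,
\label{cond}
\end{equation}
where the second formula requires $q>1$.}

To verify this, let ${\cal N}$ be a unit Gaussian. The quantities $\theta^qQ_1$ and $\theta^{q-1}Q_2$ are the left side of (\ref{llt}) for the Schwartz functions $e^{qy}{\rm Prob}({\cal N}>e^y)$ and $e^{(q-1)y}\av{({\cal N}-e^y)_+}$. Their integrals are $m_q/2q$ and $m_q/[2q(q-1)]$. In the stated range of $\theta$, therefore,
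\[
\{P,\ Q_1,\ Q_2\}(\theta,re^y)\sim e^{\ze_qy}\,P(\theta,r)\left\{1,\ \frac\theta q,\ \frac{\theta^2}{q(q-1)}\right\},
\]
uniformly for bounded $y$. The operator $r^\ga\cM$ is $\partial_y^2+(d-\ga)\partial_y$. Move it onto the weight by partial integration, insert these asymptotic forms, and move it back. This produces the factor $\ze_q(\ze_q+d-\ga)$. Equation (\ref{llt}) also gives $\partial_\theta P=O(P/\theta)$, so the source terms in (\ref{bal}) have relative size $r^{2+\ga}/\theta^2$. That tends to zero, because $\ze_q'\le\ze_q/q\le1$. This proves (\ref{cond}).

Equation (\ref{cond}) separates two assertions that are combined in the linear ansatz. The first is that $H$ is proportional to $\theta$. In the ranges covered by (\ref{cond}), this is asymptotically true over any fixed ratio of values of $\theta$, whatever the exponents may be. The second is that the slope is the same for all $q$, which is equivalent to the ansatz exponents $\ze_q(\ze_q+d-\ga)=qd\ga/2$. Nearly linear conditional means over a limited range of $\theta$, such as have been measured \cite{Lin}, therefore do not by themselves determine the exponents.

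The results have definite limits. They hold at fixed $q$ as $r\to0$, for a velocity field with no outer cutoff, and they give no numerical value for $\ze_q$ or for the spectral gap. They do not describe the far tail, where $|\theta|$ exceeds the large-scale fluctuations of $T$, and they do not decide whether $\ze_q$ has a finite limit as $q\to\infty$. They do show that such a limit can never be attained. The critical order of Ref.~\cite{BL} can arise only in the limit $d\to\infty$; at any finite $d$ it is at most a smooth crossover.

\end{document}
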